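\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vp}{V_N^{\rm per}}
\newcommand{\Gr}{G^{\rm reg}}
\newcommand{\one}{\mathbf 1}

\title{The ground state energy of a Bose gas in the Gross-Pitaevskii regime\\ beyond the logarithmic correction}
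\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ bosons on the unit torus in the Gross-Pitaevskii regime, with an arbitrary radial repulsive potential $V$ of finite scattering length. Hard cores and slowly decaying tails are allowed. We determine the leading deviation of the ground state energy from the expansion that ends with Wu's term of order $(\log N)/N$. If $|x|V$ is integrable at infinity, the deviation is an explicit constant times $1/N$. Otherwise it is an explicit, larger, negative term. This gives a necessary and sufficient condition for Wu's formula, which fails for tails of order $|x|^{-4}$.
\end{abstract}

\section{Introduction}

We study $N$ bosons on the unit torus $\Lambda\simeq[-1/2,1/2]^3$, with Hamilton operator
\[
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}^N\Vp(x_i-x_j),\qquad V_N=N^2V(N\cdot),\quad \Vp=\sum_{z\in\bZ^3}V_N(\cdot+z),
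\]
defined as a quadratic form on $L^2_s(\Lambda^N)$. We only assume that
\begin{equation}\label{V}
V:\bR^3\to[0,\infty]\text{ is measurable, radial, not a.e. zero, and }\int_{|x|>R_0}V<\infty\text{ for some }R_0 .
\end{equation}
Let $f$ minimize $\int(2|\nabla f|^2+Vf^2)$ subject to $1-f\in\dot H^1(\bR^3)$. The minimum is $g:=8\pi\fa$, where $\fa$ is the scattering length. The positive measure $\mu=2\Delta f$ has mass $g$ and equals $Vf$ on $|x|>R_0$.

The leading term $4\pi\fa N$ of the ground state energy $E_N$ goes back to \cite{Dy,LY}, and the terms of order one to \cite{BBCS}. For compactly supported $V\in L^3$, Caraci, Olgiati, Saint Aubin and Schlein \cite{COSS} proved that $E_N=E_N^W+O((\log N)^{1/2}/N)$, where
\begin{gather*}
E_N^W=4\pi\fa(N-1)+e_\Lambda\fa^2+\sum_pB_p(g)-c_W\fa^4\,\frac{\log N}N,\qquad c_W=64\pi\Big(\frac{4\pi}3-\sqrt3\Big),\\
B_p(x)=\frac12\Big[\sqrt{|p|^4+2xp^2}-p^2-x+\frac{x^2}{2p^2}\Big].
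\end{gather*}
Sums over $p$ always run over $\Lambda_+^*=2\pi\bZ^3\setminus\{0\}$. With $G(x)=\sum_pe^{ip\cdot x}/p^2$ and $\Gr(x)=G(x)-1/(4\pi|x|)$ on $\bR^3$, the finite volume constant is $e_\Lambda=-16\pi^2G_0$, where $G_0=\Gr(0)$. It is remarked in \cite{COSS} that the error could be reduced to $O(1/N)$.

For hard spheres, an upper bound with error $o(1)$ was obtained in \cite{BCOPS}. Reichmann and Triay \cite{RT} treat even integrable potentials with $\int_{|x|>R}V\le CR^{-\gamma}$, $\gamma>1$. Their error is $O(N^{-c})$ with $c<1/13$, and they expect the logarithmic term to persist in this class. In the thermodynamic limit, the Lee-Huang-Yang term is established in \cite{YY,FS,BBCOS}, and an upper bound containing the logarithmic term of Wu \cite{W} is proved in \cite{BOSS}.

We determine the leading behaviour of $E_N-E_N^W$ for every potential satisfying \eqref{V}. The answer involves some quantities that depend on $\fa$ alone. Set
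\[
\alpha_p=\sqrt{1+2g/p^2},\qquad M_p=\alpha_p-1,\qquad\sigma_p=\alpha_p^{-1}-1,\qquad Y_p=M_p+\sigma_p .
\]
Let $\overline G(\rho)$ be the mean of $\Gr$ over the sphere $|x|=\rho$, and let
\[
\mathsf c(\rho)=\sum_p\Big(\sigma_p+\frac g{p^2}\Big)\frac{\sin(|p|\rho)}{|p|\rho}-g\,\overline G(\rho),\qquad\kappa(\rho)=\frac{\mathsf c(0)-\mathsf c(\rho)}2 .
\]
Let $\cP$ be the set of $\bp=(p_1,p_2,p_3)\in(\Lambda_+^*)^3$ with $p_1+p_2+p_3=0$. With $W_\bp=\frac12\sum_{i<j}p_i\cdot p_j\,M_{p_i}M_{p_j}$, define
\begin{align*}
\Gamma^{(2)}_t={}&\frac g8\mathsf c(0)^2+\frac{g^2G_0}4+\sum_p\Big[p^2\Big(\frac{Y_p^2}4+\frac{Y_pM_p^2}2-\frac{3M_p^3}4-\frac{M_p^4}{16}\Big)-\frac g8\sigma_p^2\Big]\\
&-\frac18\sum_{\cP}e^{-tp_1^2}(g+p_1^2\sigma_{p_1})\sigma_{p_2}\sigma_{p_3},\\
\Gamma_t^{(3)}={}&-\frac16\sum_{\cP}\frac{e^{-t\bp^2}\,W_\bp^2}{\alpha_{p_1}\alpha_{p_2}\alpha_{p_3}\sum_ip_i^2\alpha_{p_i}},\qquad
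\Gamma(\fa)=\lim_{t\to0}\Big[\Gamma_t^{(2)}+\Gamma_t^{(3)}-\frac{c_W}2\fa^4\log t\Big].
\end{align*}

We also need one constant from three-body scattering in $\bR^3$. Write $x_{ij}=x_i-x_j$. Let $\mathsf h=-\sum_{i\le3}\Delta_{x_i}+\sum_{i<j\le3}V(x_{ij})$ act on translation invariant functions, in $L^2(\bR^6,dx_{12}dx_{13})$. Put
\begin{gather*}
S=-2\sum_{\rm cyc}f(x_{23})\nabla f(x_{12})\cdot\nabla f(x_{13}),\qquad \Xi(k)=\frac14\Big[k^2\,\widehat{(1-f^2)}(k)^3-\frac{\hat\mu(k)^3}{|k|^4}\Big],\\
\fd_T^{(2)}=\int(1-e^{-Tk^2})\,\Xi(k)\frac{dk}{(2\pi)^3},\qquad\fd_T^{(3)}=-\frac16\int_0^T\langle S,e^{-\tau\mathsf h}S\rangle\,d\tau,\\
\fd(V)=\lim_{T\to\infty}\Big[\fd_T^{(2)}+\fd_T^{(3)}+\frac{c_W}2\fa^4\log T\Big]+\int\frac{\hat\mu(k)^3-g^3}{4|k|^4}\frac{dk}{(2\pi)^3}.
\end{gather*}
Finally, we measure the tail of $V$ by the increasing sequence
\[
\fm_N=1+\int_{|x|>R_0}\min(|x|,N)\,V(x)\,dx=o(N).
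\]

\begin{theorem}\label{main}
Assume \eqref{V}. The limit $\Gamma(\fa)$ exists, and the following holds as $N\to\infty$.
\begin{itemize}
\item[(i)] If $\int_{|x|>R_0}|x|V<\infty$, then $\fd(V)$ exists and is finite, and
\[
E_N=E_N^W+\frac{\Gamma(\fa)+\fd(V)}N+o(N^{-1}).
\]
\item[(ii)] If $\int_{|x|>R_0}|x|V=\infty$, then
\[
E_N=E_N^W-(1+o(1))\int_{|x|>R_0}V(x)\,\kappa(|x|/N)\,dx .
\]
Here $\kappa(\rho)$ is comparable to $\min(\rho,1)$, so the integral is comparable to $\fm_N/N$. Moreover $\kappa(\rho)\sim6\pi\fa^2\rho$ as $\rho\to0$.
\end{itemize}
\end{theorem}

\noindent{\it Remarks.}
\begin{itemize}
\item[1)] It follows that Wu's formula $E_N=E_N^W+o((\log N)/N)$ holds \emph{if and only if} $\fm_N=o(\log N)$. Case (i) contains the potentials of \cite{COSS}, hard spheres, and the radial potentials of \cite{RT}.
\item[2)] If $V(x)\sim v|x|^{-4}$ at infinity, $v>0$, the coefficient of $(\log N)/N$ in $E_N$ is $-c_W\fa^4-24\pi^2\fa^2v$, which is not universal. If $V(x)\sim v|x|^{-\gamma}$ with $3<\gamma<4$, then $E_N-E_N^W\sim-4\pi vN^{3-\gamma}\int_0^\infty\kappa(\rho)\rho^{2-\gamma}d\rho$.
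\item[3)] A three-body parameter at this order is predicted in the physics literature \cite{W,BDS,T}. As a check on $\Gamma$, its terms of order $\fa^2$ and $\fa^3$ are $g^2G_0/4$ and $g^3(G_0^2-7\sum_p|p|^{-4})/8$. They agree with the formal expansion \cite[Eq.~(5)]{BDS} for $n$ bosons in a box of side $L$, at $n=L=N$.
\item[4)] The proof does not use the results of \cite{BBCS,COSS}. We test the Schr\"odinger equation against a Jastrow function with a triplet factor. Such functions are classical in the theory of liquid helium \cite{F}, and this way of testing is known as the mixed estimator in Monte Carlo work \cite{KLV}. Our a-priori bound completes a square in the spirit of \cite{B,BBCO}.
\item[5)] We do not treat non-radial potentials or the thermodynamic limit.
\end{itemize}

\section{Correlated states and proof of Theorem \ref{main}}\label{sec2}

Constants depend only on $V$, and $N$ is large. On the torus, $|x|$ is the distance to the origin. We write $\ph_{ij}=\ph(x_{ij})$, $\check X=\sum_pX_pe^{ip\cdot x}$ and $(X*X')_p=\sum_{q\ne0,p}X_qX'_{p-q}$. For vector fields, $(b\star b')(x)=\int_\Lambda b(y)\cdot b'(y+x)dy$. For quantities depending on $N$ and on a parameter $t\in(0,1)$,
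\[
X\simeq X'\quad\text{means}\quad\lim_{t\to0}\limsup_{N\to\infty}N|X-X'|/\fm_N=0 .
\]
Let $f_N=f(N\cdot)$, $\mu_N=2\Delta f_N$ and $g_p=\hat\mu(p/N)$. Then $|g_p|\le g$ and $g_p\to g$ for each $p$. Define
\[
\cB_N=-\frac14\iint\Gr\Big(\frac{x-y}N\Big)d\mu(x)d\mu(y)+\sum_pB_p(g_p).
\]
Since $1-f=(8\pi|x|)^{-1}*\mu$, Newton's theorem and the definition of $\fm_N$ give
\begin{equation}\label{newton}
0\le1-f\le\min\Big(1,\frac\fa{|x|}\Big),\qquad0\le f'\le\frac{1-f}{|x|},\qquad\int\min(|x|,N)\,d\mu\le C\fm_N .
\end{equation}
Our goal is the formula
\begin{equation}\label{master}
E_N\simeq4\pi\fa(N-1)+\cB_N+N^{-1}\big[\Gamma_t^{(2)}+\Gamma_t^{(3)}+\fd^{(2)}_{N^2t}+\fd^{(3)}_{N^2t}\big].
\end{equation}

To prove it we may truncate $V$. The potentials $\min(V,j)\one_{|x|\le j}$ increase to $V$. By monotone convergence of forms, $E_N$ and $\fa$ converge as $j\to\infty$, the semigroups $e^{-\tau\mathsf h}$ converge strongly, and $\nabla f$ converges in $L^2$. Hence $S$ converges in $L^2$ and $\mu$ converges narrowly. So, for fixed $N$, both sides of \eqref{master} converge uniformly in $t$ (for $\fd^{(2)}$ use \eqref{Xi} below). Also, \eqref{newton} holds uniformly in $j$.

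Except in the proof of Theorem \ref{main}, we therefore replace $V$ by its truncation at a level $j(N)$ so large that all these quantities change by less than $N^{-10}$. No estimate will depend on $j(N)$. We write $H^{(n)}$ for the Hamiltonian of $n\le N$ particles with the interaction $\Vp$, and $E^{(n)}$, $\Psi^{(n)}>0$ for its ground state energy and normalized ground state.

We now construct the pair function. Let $a_p=(1+2g_p/p^2)^{1/2}-1$, so that $a_p\to M_p$, and define functions of mean zero by
\[
\hat u(p)=\frac{a_p}{2N},\qquad\hat\omega(p)=\frac{g_p}{2Np^2},\qquad\hat s(p)=\frac{a_p^2}4,\qquad\text{so that }u=\omega-\frac sN .
\]
Fix $\theta=1/100$ and $r=N^{-1+\theta}$. Let $\varpi(\rho)=\rho^{-1}(1+N\rho)^{-1}$. The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{pair}
The means of $\Gr(x-\cdot)$ over spheres centred at the origin are bounded in $W^{1,\infty}(\Lambda,dx)$, uniformly in the radius. There is an even periodic $\ph>0$ with $\|\ph\|_2=1$ and the following properties on $[-1/2,1/2]^3$.
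\begin{itemize}
\item[(i)] $\ph=f_Ne^{\ell/N}$, with $\|\ell\|_{W^{1,\infty}}\le C$ and $\|\ell-N(1-f_N-u)\|_{W^{1,\infty}}\le C/N$.
\item[(ii)] $(-2\Delta+\Vp)\ph=w\ph$, with $w=g/N+2N\nabla u\star\nabla u+w'$ and $\ph|w'|\le C\varpi(|x|)/N$.
\item[(iii)] Let $b=\nabla\log\ph$, $b^s=\one_{|x|<r}\nabla\log f_N$ and $\beta=b-b^s$. Then $\beta$ is a gradient, and $\operatorname{div}\beta$ has total variation at most $C/N$.
\end{itemize}
\end{lemma}

Put $m=\ph^2-1$, which has mean zero. From the lemma and \eqref{newton} we read off
\begin{equation}\label{point}
\begin{gathered}
|m|\le\frac C{1+N|x|},\qquad|\nabla\ph|+|\nabla u|\le C\varpi(|x|),\qquad|w\ph|+N|\ph-1+u|\le\frac C{N|x|},\\
\log\ph\le-u+\frac C{N^2}\le\frac CN,\qquad|\beta|\le\frac C{N(|x|+r)^2},\qquad|\nabla m+2\nabla u|+\one_{|x|>r}|\beta+\nabla u|\le\frac C{N^2|x|^3}.
\end{gathered}
\end{equation}
Each of the fields $\mathsf b=\beta,\nabla u,\nabla m$ equals $-\nabla G*\operatorname{div}\mathsf b$, and its divergence has total variation $O(1/N)$. Hence, for every odd field $\delta$,
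\begin{equation}\label{modulus}
\|\mathsf b(\cdot+y)-\mathsf b\|_1\le\frac CN|y|\log\Big(2+\frac1{|y|}\Big),\qquad\|\delta\star\mathsf b\|_1\le\frac CN\int|\delta(y)||y|\log\Big(2+\frac1{|y|}\Big)dy .
\end{equation}
Moreover $2N\beta$, $2N\nabla\ph$ and $N\nabla m$ converge to $-\nabla\check M$ in $L^1$.

Let $F_n=\prod_{i<j\le n}\ph_{ij}$, $\bar F_n=F_n/\|F_n\|_2$ and $F=\bar F_N$. In Section \ref{sec3} we compute the energy of $F$.

\begin{theorem}\label{jastrow}
$\langle F,H_NF\rangle\simeq4\pi\fa(N-1)+\cB_N+N^{-1}\big[\Gamma_t^{(2)}+\fd^{(2)}_{N^2t}\big]$.
\end{theorem}

In particular $E^{(n)}\le gN/2+C$. This enters the following a-priori bounds, proved in Appendix \ref{appB}.

\begin{prop}\label{apri}
We have $0\le E^{(n)}-E^{(n-1)}\le C$ for $n\le N$. Let $N-3\le n\le N$, and let $\Psi$ be a real normalized bosonic eigenfunction of $H^{(n)}$ with eigenvalue at most $E^{(n)}+1$.
\begin{itemize}
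\item[(i)] For $x\in\Lambda^l$ we have $\|\Psi(x,\cdot)\|_2\le C^l$. If $2\le l\le4$, also $\|\Psi(x,\cdot)\|_2\le Cf_N(|x_{12}|)$.
\item[(ii)] $n\|(-\Delta_{x_1})^{1/8}\Psi\|_2^2\le C$.
\end{itemize}
\end{prop}

In Section \ref{sec4} we use these bounds to find the energy that $F$ misses.

\begin{theorem}\label{triplet}
$E_N-\langle F,H_NF\rangle\simeq N^{-1}\big[\Gamma_t^{(3)}+\fd^{(3)}_{N^2t}\big]$.
\end{theorem}

We need two heat kernel bounds for translation invariant functions of three particles. Let $d$ and $D$ be the smallest and the largest of the three distances. Let $\varsigma$ be $\varpi$ or $(\cdot+\rho)^{-\gamma}$, with $\rho\ge0$ and $0<\gamma<3$. Then $\varsigma(d)\varsigma(D)$ is comparable to $\sum_{\rm cyc}\varsigma(|x_{12}|)\varsigma(|x_{13}|)$. The heat kernel is bounded by a product of Gaussians in $x_{12}$ and $x_{13}$. Therefore
\begin{equation}\label{heat}
|K|\le\varsigma(d)\varsigma(D)\quad\Longrightarrow\quad|e^{\tau\Delta}K|+\sqrt\tau\,|\nabla e^{\tau\Delta}K|\le C\varsigma(d+\sqrt\tau)\,\varsigma(D+\sqrt\tau).
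\end{equation}
This holds on $\bR^6$ for all $\tau$, and on the torus for $\tau\le1$.

Next, let $H$ be $H^{(3)}$, or the operator $\mathsf h$ with $V_N$ in place of $V$. The kernel of $\cD_\tau=e^{\tau\Delta}-e^{-\tau H}$ is non-negative. For $\mathsf s=\varpi(d)\varpi(D)$ and the same values of $\tau$,
\begin{equation}\label{defect}
N^4\langle\mathsf s,\cD_\tau\mathsf s\rangle\le CN^{-1/4}\tau^{-9/8}.
\end{equation}
Indeed, the two-body semigroup maps $1$ to a function that is at least $f_N$ on $\bR^3$. On the torus it is at least $\ph-C/N$, by Duhamel's formula and \eqref{point}. The Feynman-Kac formula then gives $\cD_\tau1\le C/(Nd)$. Now use the kernel inequality $\cD_{2\tau}\le\cD_\tau e^{\tau\Delta}+e^{\tau\Delta}\cD_\tau$, H\"older's inequality $\cD_\tau K\le(\cD_\tau1)^{1/4}(e^{\tau\Delta}K^{4/3})^{3/4}$, and \eqref{heat}.

\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{jastrow} and \ref{triplet} give \eqref{master}. We evaluate its right-hand side.

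\emph{Step 1: the terms $\fd_T$.} Let $\mathsf j=(1-f)^2$, so that $\widehat{1-f^2}=\hat\mu/k^2-\hat{\mathsf j}$. The function $A(\rho)=\rho(1-f(\rho))=(8\pi)^{-1}\int\min(1,\rho/|y|)d\mu(y)$ increases to $\fa$, and
\[
2\pi^2\fa^2-|k|\,\hat{\mathsf j}(k)=4\pi\int_0^\infty\frac{\sin(|k|\rho)}\rho\,(\fa^2-A(\rho)^2)\,d\rho .
\]
This alternating integral is bounded by its part over $\rho\le\pi/|k|$, hence by $C\int\min(|k||y|,1)d\mu$. The same bound holds for $g-\hat\mu(k)$. Also $|\hat{\mathsf j}|\le C/k^2$, because $\Delta\mathsf j$ is a finite measure. With $\Xi_1=\Xi+96\pi^4\fa^4|k|^{-3}\one_{|k|\le1}$ we obtain
\begin{equation}\label{Xi}
|\Xi(k)|\le C\min(|k|^{-3},|k|^{-4}),\qquad|\Xi_1(k)|\le C\fm_N^{1/2}|k|^{-5/2}\quad\text{for }N^{-1}\le|k|\le1 .
\end{equation}

Let $S_0$ be obtained from $S$ by replacing $\nabla f$ with $\fa x/|x|^3$ and $f$ with $1$. Consider the triangle with sides $p_1,p_2,p_3$, circumradius $R$ and angles $\vartheta_i$. The Fourier transform of $S_0$ is
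\[
W^0_\bp=\frac{g^2}2\sum_{i<j}\frac{p_i\cdot p_j}{p_i^2p_j^2}=-\frac{g^2}{4R^2}.
\]
We have $|p_i|=2R\sin\vartheta_i$ and, on rotation invariant functions, $dp_1dp_2=512\pi^2R^5\prod_i\sin^2\vartheta_i\,dR\,d\vartheta_1d\vartheta_2$. Hence
\begin{equation}\label{c2}
\frac16\int\frac{(W_\bp^0)^2}{\bp^2}\chi(|\bp|)\frac{dp_1dp_2}{(2\pi)^6}=c_2\fa^4\int_0^\infty\chi(\rho)\frac{d\rho}\rho,\qquad c_2=\frac{256}3\int\frac{\prod_i\sin^2\vartheta_i}{\sum_i\sin^2\vartheta_i}d\vartheta_1d\vartheta_2 .
\end{equation}
The last integral is half of the integral over $[0,\pi]^2$. Averaging over $\vartheta_1-\vartheta_2$ gives
\[
c_2=\frac{32\pi}3\int_0^\pi\tan^2\vartheta\,\Big[3\cos^2\vartheta-2+\frac{4\sin^3\vartheta}{\sqrt{4-\cos^2\vartheta}}\Big]d\vartheta=\frac{32\pi}3\Big(\frac{7\pi}2-6\sqrt3\Big)=c_W-48\pi^2 .
\]
Since $|\nabla f-\fa x/|x|^3|=\mu(|y|>|x|)/(8\pi x^2)$, we have $|S-S_0|\le C\fm_N^{1/2}(d^{-1/2}+N^{-1/2})d^{-2}D^{-2}$. By \eqref{heat}, \eqref{c2} and the unscaled form of \eqref{defect},
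\[
\Big|\frac16\langle S,e^{-\tau\mathsf h}S\rangle-\frac{c_2\fa^4}{2\tau}\Big|\le C\fm_N^{1/2}\tau^{-9/8}\qquad(1\le\tau\le N^2).
\]
Together with \eqref{Xi}, this shows that $\fd_T^{(2)}+\fd_T^{(3)}+\frac12c_W\fa^4\log T$ is $O(\fm_N^{1/2})$ for $1\le T\le N^2$. In case (i) it converges as $T\to\infty$.

\emph{Step 2: the terms $\Gamma_t$.} We have $(g+p^2\sigma_p)(\sigma*\sigma)_p=\frac3{16}g^4|p|^{-3}+O(|p|^{-7/2})$, so $\Gamma_t^{(2)}-24\pi^2\fa^4\log t$ converges. Let $p_*=\min_i|p_i|$. Without the factor $e^{-t\bp^2}$, the summand of $\Gamma_t^{(3)}$ is $(W^0_\bp)^2/\bp^2+O(|\bp|^{-6}p_*^{-2})$. The gradient of the first term is $O(|\bp|^{-6}p_*^{-1})$. Both bounds are summable over $\cP$. Comparison with \eqref{c2} shows that $\Gamma_t^{(3)}-\frac12c_2\fa^4\log t$ converges. Thus $\Gamma(\fa)$ exists.

\emph{Step 3: the term $\cB_N$.} Let $\cB_\infty=e_\Lambda\fa^2+\sum_pB_p(g)$ and $\varrho(k)=\int\min(k^2y^2,1)d\mu(y)$. Then $|g-\hat\mu|\le2\varrho$. Let $\overline G(\rho,\rho')$ be the mean of $\Gr(x-y)$ over $|x|=\rho$, $|y|=\rho'$. It is bounded, and it equals $G_0+(\rho^2+\rho'^2)/6$ if $\rho+\rho'<1$.

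In case (i), $N\varrho(p/N)\to0$ for each $p$. Also, $\varrho(k)/|k|^4$ is radially decreasing and integrable. Since $B_p'(x)=3x^2/(4|p|^4)+O(|p|^{-6})$, dominated convergence of Riemann sums gives
\[
N(\cB_N-\cB_\infty)\to\int\frac{\hat\mu^3-g^3}{4|k|^4}\frac{dk}{(2\pi)^3}.
\]
Letting $N\to\infty$ and then $t\to0$ in \eqref{master} proves (i).

In case (ii) we linearize $\cB_N$ around $\mu=g\delta_0$. As $2B_p'(g)=\sigma_p+g/p^2$, the linear term is $-\int\kappa(|x|/N)d\mu$. The quantity $\overline G(\rho,\rho')-\overline G(\rho)-\overline G(\rho')+G_0$ vanishes for $\rho,\rho'<1/2$ and is $O(\min(\rho,\rho',1))$ by Lemma \ref{pair}. So the remainder is at most
\[
C\fm_N^2N^{-2}+C\sum_p\varrho(p/N)^2|p|^{-4}=o(\fm_N/N).
\]
Here we split the sum at $|p|=\eps N$ and used $\sum_p\varrho(p/N)|p|^{-4}\le C\fm_N/N$ and $\fm_N\to\infty$. Since $f\to1$ at infinity, we may replace $d\mu$ by $\one_{|x|>R_0}V\,dx$. By Steps 1 and 2, the other terms in $E_N-E_N^W$ are $o(\fm_N/N)$.

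It remains to bound $\kappa$. We have $0<\sigma_p+g/p^2\sim3g^2/(2|p|^4)$, and $\overline G(\rho)-G_0=\rho^2/6$ for $\rho<1$. This gives the claims for $\rho<1$. For $\rho\ge1$, split the heat kernel representation of $G$ at time $1/(4\pi)$. With $\eps_0=\sum_{z\in\bZ^3\setminus0}e^{-\pi z^2}/(4\pi^2z^2)<0.01$, this gives $G\ge-1/(4\pi)-\eps_0$ and $G_0\le-3/(4\pi)+2\eps_0$. Hence $\overline G(\rho)-G_0\ge1/(4\pi)-3\eps_0>0$.
\end{proof}

\section{Pair correlations: proof of Theorem \ref{jastrow}}\label{sec3}

Let $P_i$ be integration over $x_i$, and $Q_i=1-P_i$. The Hoeffding components $K_A=\prod_{i\in A}Q_i\prod_{i\notin A}P_i\,K$ of a function $K$ are orthogonal. If $K$ has $l$ variables, its sum over all $l$-tuples of distinct particles satisfies
\begin{equation}\label{hoeff}
\Big\|\sum K(x_{i_1},\dots,x_{i_l})\Big\|_2\le C\sum_AN^{l-|A|/2}\|K_A\|_2 .
\end{equation}
For translation invariant $K$, the components with $|A|=1$ vanish.

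Let $n=N-O(1)$. Take a real orthonormal trigonometric basis $(e_i)$ of the functions of mean zero, with $-\Delta e_i=p_i^2e_i$. The variables $\zeta_i=n^{-1/2}\sum_je_i(x_j)$ converge, with all moments, to independent standard Gaussians. Call their law $\mathbb P$. For $X_N\in L^2_s(\Lambda^n)$ and $X\in L^2(\mathbb P)$, we write $X_N\rightsquigarrow X$ if $\|X_N-A(\zeta)\|_2\to\|X-A\|_{L^2(\mathbb P)}$ for every polynomial $A$ in finitely many variables. States with fixed occupation numbers of the modes $e_i$ converge in this sense to Hermite polynomials \cite{DM}. Consequently, every normalized sequence satisfying Proposition \ref{apri}(ii) has a convergent subsequence.

\begin{lemma}\label{gauss}
(i) $\|\bar F_n\|_q\le C_q$ for $q<\infty$, and $\bar F_n\rightsquigarrow X_F>0$. Under $X_F^2d\mathbb P$ the $\zeta_i$ are independent centred Gaussians with variances $1/\alpha_{p_i}$.

(ii) For $l\le3$ and uniformly in $x\in\Lambda^l$, the function $\bar F_n(x,\cdot)/F_l(x)$ is bounded in every $L^q$, $q<\infty$, and equals $\bar F_{n-l}+O(N^{-1/2})$ in $L^{9/4}$.
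\end{lemma}

\begin{proof}
By \eqref{point}, $F_n^q\le C_q\exp(-q\sum_{i<j}u_{ij})$. Write $u=u^<+u^>$ with $\hat u^<(p)=e^{-\eps p^2}|a_p|/(2N)$. Since $\hat u^<\ge0$, we have $\sum_{i<j}u^<_{ij}\ge-C_\eps$. Since $(1-e^{\eps\Delta})\omega\ge-\eps g/N$ and $s$ is bounded, $u^>\ge-C/N$ for large $N$, with $C$ independent of $\eps$. Also $\|u^>\|_2\le C\eps^{1/4}/N$.

The functions $\phi_j(x)=\sum_{i<j}u^>(x-x_i)$ have mean zero and are bounded below. So $I_j=\int e^{-2q\phi_j(x)}dx\le\exp(C_q\|\phi_j\|_2^2)$. The product $\prod_je^{-2q\phi_j(x_j)}/I_j$ has integral one. By Cauchy-Schwarz and H\"older,
\[
\Big(\int e^{-q\sum_j\phi_j(x_j)}\Big)^2\le\int\prod_jI_j\le\max_j\int\exp\big(C_qN\|\phi_j\|_2^2\big).
\]
The variable $\|\phi_j\|_2$ has mean $O(\eps^{1/4}N^{-1/2})$ and changes by $O(\eps^{1/4}/N)$ when one particle moves. By the bounded differences inequality, the last integral is bounded for small $\eps$. Thus $\|F_n\|_q\le C_q$.

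Outside a set of measure $O(N^2r^3)$, no pair is closer than $r$. For $|x|>r$ we have $|\log\ph+u|\le CN^{-2}|x|^{-2}$. By \eqref{hoeff}, $\log F_n+\sum_{i<j}u_{ij}$ is therefore a bounded constant, up to an error that vanishes in measure. Since $\sum_{i<j}u_{ij}\rightsquigarrow\frac14\sum_iM_{p_i}(\zeta_i^2-1)$, part (i) follows.

For (ii), let $\Pi(y)=\prod_j\ph(y-x_j)$, which is bounded by \eqref{point}. Then $\Pi^2=\sum_k\pi_k$, where $\pi_k$ is the $k$-th elementary symmetric polynomial in the $m(y-x_j)$. Burkholder's inequality and induction on $k$ give
\begin{equation}\label{sym}
\|\pi_k\|_{5/2}\le(CN^{1/2}\|m\|_{5/2})^k\le(CN^{-1/2})^k .
\end{equation}
The function in (ii) is a constant times $\Pi(x_1)\cdots\Pi(x_l)\bar F_{n-l}$. By \eqref{sym} and normalization, the constant is $1+O(N^{-1/2})$, and (ii) follows.
\end{proof}

Let $\nu_l=F_l^2y_l$ be the $l$-particle marginal of $F^2$. We abbreviate $\sigma_i=\sigma_{p_i}$, and similarly for $M$ and $Y$.

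\begin{lemma}\label{corr}
$N(y_2-1)\to\check Y$ uniformly. The Hoeffding decomposition $y_3=c_3+\sum_{i<j}\mathsf y_{ij}+\mathsf z$ satisfies $c_3\to1$, $N\mathsf y\to\check Y$ uniformly, $|\mathsf z|\le CN^{-2}d^{-1/2}$, and
\[
N^2\hat{\mathsf z}(\bp)\to\sigma_1\sigma_2\sigma_3+\sum_{i<j}Y_iY_j\qquad(\bp\in\cP).
\]
\end{lemma}

\begin{proof}
Let $h_k=(\bar F_n^2)_{\{1,\dots,k\}}$. By Lemma \ref{gauss}, $\sum_k\binom nk\|h_k\|_2^2\le C$ and $N\hat h_2(p)\to\sigma_p$. Likewise, $N^2h_4$ converges weakly to the sum of the three pairings $\check\sigma_{12}\check\sigma_{34}+\cdots$.

To find $h_3$, write $\bar F_{n+1}^2=c\,\Pi(x_1)^2\bar F_n^2$. Integrating over $x_1$ and using \eqref{sym}, we see that the third component of $\bar F_{n+1}^2/c$ is $h_3+O(N^{-5/2})$ in $L^2$. Now take instead the component $\{1,2,3\}$ of $\sum_k\pi_k(x_1)\bar F_n^2$. The term $k=1$ has Fourier coefficients
\[
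\hat m(p_1)\big[(n-2)\hat h_3(\bp)+\hat h_2(p_2)+\hat h_2(p_3)\big].
\]
By symmetry in $x_2,\dots,x_{n+1}$, the term $k\ge2$ has norm at most $CN^{-1}(CN^{-1/2})^k$. By Wick's rule, $N^2$ times the coefficient of the term $k=2$ tends to $M_2M_3(1+\sigma_2)(1+\sigma_3)=\sigma_2\sigma_3$. Since $1-N\hat m(p)\to\alpha_p\ge1$ uniformly in $p$, we can solve for $h_3$:
\begin{equation}\label{h3}
\|h_3\|_2\le CN^{-2},\qquad N^2\hat h_3(\bp)\to\sigma_1\sigma_2\sigma_3+\sum_{i<j}\sigma_i\sigma_j .
\end{equation}

For $l=2,3$, let $n=N-l$, $m_i=m(x_i-\cdot)$, $v=\prod_{i\le l}(1+m_i)-1$ and $\bar v=\int v$. Expanding $\prod_j(1+v(x_j))$ gives
\[
y_l=c\sum_k\binom nk(1+\bar v)^{n-k}\langle v^{\otimes k},h_k\rangle,\qquad c\to1 .
\]
Here $\|v\|_2\le C/N$, $|\bar v|\le CN^{-2}$ and $\|m_1m_2\|_2\le CN^{-2}(|x_{12}|+1/N)^{-1/2}$. By \eqref{h3}, the terms $k\ge3$ sum to $O(N^{-2})$. Up to a constant and an error $O(N^{-2}(d+1/N)^{-1/2})$, the terms $k=0,2$ give
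\[
c\sum_{i<j}\big(n\,m*m+n(n-1)\,m*h_2*m\big)(x_{ij}).
\]
Multiplied by $N$, the bracket converges uniformly to $\check Y$, because $M^2(1+\sigma)=Y$. The constant is fixed by $\int\nu_l=1$. Finally, expanding $\nu_3=\prod_{i<j}(1+m_{ij})\,y_3$ gives $N^2\hat h_3=N^2\hat{\mathsf z}+\sum_{i<j}(\sigma_i\sigma_j-Y_iY_j)+o(1)$ on $\cP$. Now use \eqref{h3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jastrow}]
We have
\begin{equation}\label{HF}
H_NF=\Big[\sum_{i<j}w_{ij}+\sum_{i<j<k}w_3(x_i,x_j,x_k)\Big]F,\qquad w_3=-2\sum_{\rm cyc}b_{12}\cdot b_{13}.
\end{equation}
Let $\Upsilon=w-g/N-\frac{N-2}2\nabla m\star\nabla m$. Using $2\ph^2b=\nabla m$ and $\int\ph^2(y_2-1)=0$, we write $\langle F,H_NF\rangle$ as the sum of
\begin{align*}
{\rm I}&=\binom N2\int w\ph^2,&{\rm II}&=-\frac32\binom N3\sum_pp^2\hat m(p)^3,\\
{\rm III}&=\binom N2\int(y_2-1)\ph^2\Upsilon,&{\rm IV}&=-\frac32\binom N3\int\nabla m_{12}\cdot\nabla m_{13}\,\big(\ph_{23}^2y_3-\nu_2(x_{23})\big).
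\end{align*}

\emph{Term I.} Let $\lambda=e^{\ell(0)/N}$, $\bar\ph=\int\ph$ and $\xi=\ph-\bar\ph+\lambda\omega$. Lemma \ref{pair} gives
\[
\ell(0)\to\ell_0:=\frac14\sum_pM_p^2-\frac{gG_0}2,\qquad N^2(1-\bar\ph)\to\frac18\sum_pM_p^2,\qquad\Big|\nabla\xi-\frac{\nabla s}N\Big|\le\frac C{N^2|x|}.
\]
Thus $\hat\xi(p)=a_p^2/(4N)+z_p/(2N^2p^2)$ with $\sum_pz_p^2/p^2\le C$. The coefficients $z_p$ will cancel. Put $J=\frac12\iint\Gr(x-y)d\mu_Nd\mu_N$, so that $N^2J\to g^2G_0/2$. Completing the squares,
\[
\int w\ph^2=2\|\nabla\xi\|_2^2+\int_{\bR^3}V_N(\ph-\lambda f_N)^2+(2\lambda\bar\ph-\lambda^2)\frac gN-\lambda^2J .
\]
In the central cell, $|\ph-\lambda f_N|\le Cf_N|x|/N$. Outside it, $|\ph-\lambda f_N|\le C/(1+N\operatorname{dist}(x,\bZ^3))$. By \eqref{shell}, the spherical means of this bound and of its square are $O(1/N)$ and $O(N^{-2}\log N)$. Hence
\begin{equation}\label{Verr}
\int V_N|\ph-\lambda f_N|\le C\fm_NN^{-3},\qquad\int V_N(\ph-\lambda f_N)^2\le C\fm_NN^{-4}\log N .
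\end{equation}
Omitting the index $p$, we obtain
\begin{align*}
{\rm I}\simeq{}&4\pi\fa(N-1)-\frac{N^2J}2+\sum_p\frac{p^2a^4}{16}\\
&+\frac1N\Big\{\frac{g^2G_0}4(1-2\ell_0)-\frac g2\ell_0^2+\sum_p\Big[\frac{M^2z}4-\frac{gM^2}8-\frac{p^2M^4}{16}\Big]\Big\}.
\end{align*}

\emph{Term II.} Since $m=2(\ph-1)+(\ph-1)^2$, we have for fixed $p$
\[
-N\hat m(p)=a_p+\frac{M'_p+o(1)}N,\qquad M'_p=\frac{g\ell_0-z_p}{p^2}-\frac14(M*M)_p .
\]
For large $p$, let $\chi$ be a smooth cutoff around the origin and recall $\mathsf j=(1-f)^2$. Then $m=-2u+\chi\,\mathsf j(N\cdot)+O(N^{-2})$ in $L^2$. The Laplacian of $(1-\chi)\mathsf j(N\cdot)$ is $O(N^{-2})$ in $L^1(\bR^3)$. Therefore
\[
-N\hat m(p)=a_p-N^{-2}\hat{\mathsf j}(p/N)+\eps_p/N,\qquad\sum_p\eps_p^2\le C .
\]
All terms here are $O(p^{-2})$, and $N^{-2}|\hat{\mathsf j}(p/N)|\le C/(N|p|)$. It follows that
\[
\frac14\sum_p(1-e^{-tp^2})\,p^2\big[(-N\hat m)^3-a^3\big]\simeq N^{-4}\sum_p(1-e^{-tp^2})\,\Xi(p/N)\simeq N^{-1}\fd^{(2)}_{N^2t}.
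\]
For the last step we use \eqref{Xi}. For the part $\Xi-\Xi_1$, the Riemann sum and the integral differ by $O(\sqrt t+1/N)$. For $\Xi_1$, both are $O(\fm_N^{1/2})$, and they have the same limit if $\fm_N$ is bounded. Thus
\[
{\rm II}\simeq\sum_p\frac{p^2a^3}4+\frac1N\Big\{\fd^{(2)}_{N^2t}+\frac34\sum_pp^2M^2\big(e^{-tp^2}M'-M\big)\Big\}.
\]

\emph{Term III.} We have $\Upsilon=w'+\nabla m\star\nabla m-\frac N2(\nabla m+2\nabla u)\star(\nabla m-2\nabla u)$. By \eqref{point} and \eqref{modulus}, $\|\ph^2\Upsilon\|_1\le CN^{-2}$. By Lemma \ref{corr}, it is then enough to compute each Fourier coefficient of
\[
\ph^2\Upsilon=w\ph+(\ph-1)w\ph-(1+m)\Big(\frac gN+\frac{N-2}2\nabla m\star\nabla m\Big).
\]
By \eqref{Verr}, $\widehat{w\ph}(p)=2p^2\hat\xi(p)+o(N^{-2})$. Both $Nw\ph$ and $N$ times the last bracket converge in $L^2$ to $g+\frac12\sum_pp^2M_p^2e^{ip\cdot x}$. Hence
\[
{\rm III}\simeq\frac1{2N}\sum_pY\Big[z+p^2M(M-M')+\frac g2M+\frac14(p^2M^2)*M\Big].
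\]

\emph{Term IV.} We have
\[
\ph_{23}^2y_3-\nu_2(x_{23})=\ph_{23}^2\big(\mathsf y_{12}+\mathsf y_{13}+\mathsf z-P_1[(m_{12}+m_{13}+m_{12}m_{13})y_3]\big).
\]
Functions independent of $x_2$ or of $x_3$ do not contribute to IV, so we subtract $\mathsf y_{12}+\mathsf y_{13}$. The rest is bounded by $CN^{-2}(|x_{23}|^{-1}+d^{-1/2})$, which is integrable against $|x_{12}|^{-2}|x_{13}|^{-2}$. Lemma \ref{corr} gives
\[
{\rm IV}\simeq\frac1{4N}\Big\{\sum_pp^2M^3(M-2Y)+\sum_\cP p_2\cdot p_3\,M_2M_3\big[\sigma_1\sigma_2\sigma_3+Y_2Y_3+Y_1(\sigma_2+\sigma_3)\big]\Big\}.
\]

\emph{Summation.} We use $M\sigma=-Y$, $MY=M^2-Y$ and $p^2(M+M^2/2)=g$. Let $[X,X',X'']=\sum_\cP p_1^2X_1X'_2X''_3$. With $2p_2\cdot p_3=p_1^2-p_2^2-p_3^2$ we find
\begin{align*}
{\rm IV}\simeq\frac1N\Big\{&\sum_p\Big(\frac{p^2}4-\frac g8\Big)Y^2+\frac g8\Big(\sum_pY\Big)^2\\
&-\frac18[Y,Y,Y]+\frac14[Y,M,Y]-\frac1{16}[M^2,Y,Y]\Big\}.
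\end{align*}
In convergent sums the factor $e^{-tp^2}$ can be inserted or removed, up to $\simeq$. We now add the four terms.
\begin{itemize}
\item The terms of order one give $\cB_N$, since $p^2(a^3/4+a^4/16)=B_p(g_p)$.
\item The coefficient of $z$ is $\frac14M^2-\frac34M^2+\frac12Y(1+M)=0$.
\item The terms with $\ell_0$, together with $\frac g8(\sum Y)^2$, give $\frac g8(2\ell_0+\sum Y)^2=\frac g8\mathsf c(0)^2$.
\item II and III contain $-\frac3{16}[M^2,M,M]+\frac18[MY,M,M]+\frac18[M^2,Y,M]$. With the brackets in IV this gives $-\frac18[M^2/2+Y,\sigma,\sigma]$, cut off by $e^{-tp_1^2}$. Note that $p^2(M^2/2+Y)=g+p^2\sigma$.
\end{itemize}
What remains is $g^2G_0/4$ and the single sum in $\Gamma_t^{(2)}$.
\end{proof}

\section{Triplet correlations: proof of Theorem \ref{triplet}}\label{sec4}

In this section $X\lesssim X'$ means $X\le C(\log N)^CX'$. We put $d_r=d+r$ and $D_r=D+r$. Functions on $\Lambda^3$ are symmetric and translation invariant.

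\subsection{The triplet function}

Let $\sQ=Q_1Q_2Q_3$, $\cG=(1-\Delta)^{-1}$ and $\beta\cdot\nabla=\sum_{i\ne j}\beta_{ij}\cdot\nabla_i$. Let $w_3^\beta$ be $w_3$ with $\beta$ in place of $b$. The multiplier $\mathsf t(p)=2(N-3)\widehat{\operatorname{div}\beta}(p)$ is uniformly bounded and converges pointwise to $p^2M_p$. In particular $p^2+\mathsf t(p)\ge p^2/2$. On $\Lambda^3$ we write $\mathsf t=\sum_i\mathsf t(p_i)$. Define $\eta=\eta'+\eta''$ by
\begin{equation}\label{eta}
\eta'=-\cG\sQ(w_3^\beta-2\beta\cdot\nabla\eta'),\qquad\hat\eta''(\bp)=\one_{|\bp|\le N^\theta}\frac{1-\mathsf t}{\bp^2+\mathsf t}\,\hat\eta'(\bp),
\end{equation}
and let $\eta_0=-\cG\sQ w_3^\beta$.

\begin{lemma}\label{etab}
Equation \eqref{eta} has a solution with
\begin{gather*}
|\eta'|\lesssim N^{-2}D_r^{-2},\qquad|\nabla\eta'|\lesssim N^{-2}d_r^{-1}D_r^{-2},\qquad\sup_{x_1,x_2}\int|\nabla\eta'|\,dx_3\lesssim N^{-2},\\
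\|\eta''\|_\infty+\|\nabla\eta\|_2\lesssim N^{-2},\qquad\|\nabla\eta''\|_\infty\lesssim N^{-2+\theta}.
\end{gather*}
The first two bounds hold for $\eta'-\eta_0$ with an additional factor $N^{-\theta}$.
\end{lemma}

\begin{proof}
The bound $|K|\le d_r^{-2}D_r^{-2}$ is preserved by $\sQ$, up to a constant. By \eqref{heat}, it implies $|\cG K|\lesssim D_r^{-2}$ and $|\nabla\cG K|\le Cd_r^{-1}D_r^{-2}$. We have $|w_3^\beta|\le CN^{-2}d_r^{-2}D_r^{-2}$ and $|\beta_{ij}|\le CN^{-\theta}/d_r$. So the Neumann series for $\eta'$ converges with ratio $CN^{-\theta}$. This gives the pointwise bounds and $\|\nabla\eta'\|_2\lesssim N^{-2}$. The bounds on $\eta''$ follow by Cauchy-Schwarz in $\bp$.

Call the supremum in the statement $Z$, and let $\rho=|x_{12}|+r$. Write $w_3^\beta=-2\beta_{12}\cdot(\beta_{13}-\beta_{23})-2\beta_{13}\cdot\beta_{23}$ and use \eqref{modulus}. This gives
\[
\int\big(|w_3^\beta|+|\beta\cdot\nabla\eta'|\big)dx_3\lesssim N^{-2}\rho^{-1}+(N^{-1}Z+N^{-3})\rho^{-2}.
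\]
The absolute value of the kernel of $\nabla\cG$, integrated over $x_3$, is $O(|x_{12}|^{-2})$. The projection $\sQ$ commutes with $\nabla\cG$ and is bounded in the norm defining $Z$. Thus $Z\lesssim N^{-2}+N^{-\theta}Z$.
\end{proof}

Let $U=\sum_{i<j<k}\eta(x_i,x_j,x_k)$. Since $\eta=\sQ\eta$, decoupling and Rosenthal's inequality (see \cite{GLZ}) give, for $q\ge2$,
\[
\|U\|_q\le C_q\max_{0\le l\le3}N^{l/q+(3-l)/2}\|\eta\|_{L^q(\Lambda^l;L^2(\Lambda^{3-l}))}.
\]
Hence $\|U\|_3\lesssim N^{-1/2}$, and $\|U\|_q\le C_qN^{-\theta}$ for all large $q$. So the measure of $\{|U|>1\}$ vanishes faster than any power of $N$.

Take a smooth $\Theta>0$ which equals $e^x$ on $[-1,1]$ and is constant near $\pm\infty$. Our test function is
\[
\Phi=F\Theta(U)/\|F\Theta(U)\|_2,\qquad\|\Phi-F\|_2\lesssim N^{-1/2}.
\]
Put $\Phi_2=\ph$ and $\Phi_3=F_3e^\eta$. If two particles are held fixed, $U$ has $L^2$ norm $\lesssim N^{-1/2}$ in the others, by \eqref{hoeff}. If three are fixed, the same holds for $U-\eta(x_1,x_2,x_3)$. By Lemma \ref{gauss}(ii), for $l=2,3$ and uniformly in $x\in\Lambda^l$,
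\begin{equation}\label{condPhi}
\|\Phi(x,\cdot)/\Phi_l(x)\|_q\le C_q,\qquad\|\Phi(x,\cdot)/\Phi_l(x)-\bar F_{N-l}\|_2\le CN^{-1/4}.
\end{equation}

\subsection{The local energy}

On $\{|U|<1\}$ we have $H_N\Phi=\cE\Phi$, where
\[
\cE=\frac{H_NF}F-\Delta U-2\sum_{i\ne j}b_{ij}\cdot\nabla_iU-|\nabla U|^2 .
\]
By \eqref{point} and \eqref{HF}, both $H_N\Phi$ and $\cE\Phi$ are polynomially bounded in $L^{9/4}$. Therefore $\|H_N\Phi-\cE\Phi\|_2\le N^{-10}$.

\begin{lemma}\label{local}
There are a constant $E_*$ and an exponent $q>2$, the latter independent of $N$, such that $\cE=E_*+R+R_2+R_3$ with $\|R\|_q\le N^{-1/2-\theta/3}$. Here $R_2$ is the sum over pairs of a kernel $K_2(x_1,x_2;\cdot)$, which also depends on the other particles, and $R_3$ is the sum over triples of
\[
K_3=w_3-w_3^\beta-2b^s\cdot\nabla\eta-|\nabla\eta|^2 .
\]
They satisfy
\[
N^2\int\ph_{12}\|K_2(x_1,x_2;\cdot)\|_q\,dx_1dx_2+N^3\int F_3|K_3|\le N^{-1+3\theta}.
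\]
\end{lemma}

\begin{proof}
All terms that we place in $R$ are polynomially bounded in $L^\infty$. By interpolation, it suffices to show that their $L^2$ norm is $\lesssim N^{-1/2-\theta/2}$. Their mean goes into $E_*$. We use \eqref{hoeff} and Lemma \ref{etab} throughout.

\emph{Two different triples in $|\nabla U|^2$.} The kernels are
\[
X=\nabla_1\eta_{123}\cdot\nabla_1\eta_{124},\qquad X'=\nabla_1\eta_{123}\cdot\nabla_1\eta_{145}.
\]
Their non-zero components have $A\supset\{3,4\}$ and $A\supset\{2,3,4,5\}$, respectively. We have $\|X\|_2\lesssim N^{-4}r^{-3/2}$. The norms of $P_1X$, $P_2X$ and $X'$ are at most $\|\nabla\eta\|_2^2\lesssim N^{-4}$. So these terms belong to $R$.

\emph{The terms $-2b_{14}\cdot\nabla_1\eta_{123}$.} We put the part with $b^s$ into $R_2$. This is allowed because $\int\ph|b^s|\le Cr/N$ and $\|\sum_{j<k}\nabla_1\eta(x_1,x_j,x_k)\|_2\lesssim N^{-1}$. In the part with $\beta$, the component $\{1,2,3,4\}$ contributes $CN^2\|\beta\|_2\|\nabla\eta\|_2\lesssim N^{-1/2-\theta/2}$. The only other component is $\{2,3,4\}$. It gives the three-body kernel $\mathsf t\eta$.

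\emph{Three-body terms.} By \eqref{eta}, their total kernel is
\[
K_3+(1-\sQ)(w_3^\beta-2\beta\cdot\nabla\eta)-2\sQ\,\beta\cdot\nabla\eta''+(\mathsf t-1)\one_{|\bp|>N^\theta}\,\eta' .
\]
The last two terms lie in the range of $\sQ$ and have norm $\lesssim N^{-2-\theta}$, so they belong to $R$. The difference $w_3-w_3^\beta$ is a sum of terms $b^s_{12}\cdot b^s_{13}$ and $b^s_{12}\cdot(\beta_{13}-\beta_{23})$. By \eqref{modulus}, $\int F_3|w_3-w_3^\beta|\lesssim r^2N^{-2}$. With the bound on $\int|\nabla\eta|dx_3$ we get $N^3\int F_3|K_3|\lesssim N^{-1+2\theta}$.

\emph{Two-body terms.} Note that $P_3w_3^\beta=-2\beta\star\beta$. Up to constants, $w$ and the term with $1-\sQ$ give the kernel
\[
w'+4\beta\star\beta-2N\delta\star(\beta-\nabla u)-2(N-2)P_3(\beta\cdot\nabla\eta),\qquad\delta=\beta+\nabla u .
\]
By \eqref{modulus}, the contribution of $\delta\one_{|x|<r}$ has $L^1$ norm $\lesssim r^2/N$. We put it into $K_2$. By \eqref{point}, $\ph$ times the rest is $\lesssim N^{-2}(|x|^{-2}+N^\theta)$ in absolute value. We put its restriction to $|x|<r$ into $K_2$, and its restriction to $|x|>r$ into $R$.
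\end{proof}

By Proposition \ref{apri}(i) and \eqref{condPhi}, the lemma implies, for bounded functions $A$,
\begin{equation}\label{rough}
|\langle\Psi,A\,(H_N-E_*)\Phi\rangle|\le CN^{-1/2}\|A\|_\infty .
\end{equation}
Here $\Psi$ can be any eigenfunction as in Proposition \ref{apri}, or $\Psi=\Phi$.

\subsection{The spectral gap and the ground state at short distances}

The constructions above apply without change to $n$ particles, $N-3\le n\le N$.

\begin{lemma}\label{gap}
For these $n$, the bosonic spectral gap of $H^{(n)}$ is at least one, and $\|\Psi^{(n)}-\bar F_n\|_2\le CN^{-1/4}$.
\end{lemma}

\begin{proof}
Let $\Psi$ be as in Proposition \ref{apri}, with eigenvalue $E$. Along a subsequence, $\Psi\rightsquigarrow X$ with $\|X\|=1$. Let $A\in C_c^\infty$ depend on finitely many $\zeta_i$. Testing the eigenvalue equation with $A\Phi$ and using \eqref{rough},
\[
(E-E_*)\langle\Psi,A\Phi\rangle=-\langle\Psi,\Phi\Delta A+2\nabla\Phi\cdot\nabla A\rangle+o(1).
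\]
The part of $\nabla\Phi$ containing $\nabla U$ is negligible, because $|\nabla A|\le C$ and $\|\nabla U\|_2\lesssim N^{-1/2}$. The part containing $b^s$ is $O(N^{1/2}r)$, by Proposition \ref{apri}(i). By \eqref{hoeff},
\[
2n^{-1/2}\sum_{j\ne k}\beta_{jk}\cdot\nabla e_i(x_j)=-\mathsf t(p_i)\zeta_i+O(N^{-\theta/2})\quad\text{in }L^2 .
\]
By interpolation, these errors also vanish in some $L^q$ with $q>2$. Applying the law of large numbers to $\Delta A$, we conclude that
\[
(E-E_*)\langle\Psi,A\Phi\rangle\to\langle X,X_F\,\mathcal LA\rangle,\qquad\mathcal L=\sum_ip_i^2\big(-\partial_i^2+\alpha_{p_i}\zeta_i\partial_i\big).
\]
So $E-E_*$ converges to some $e$, and $X/X_F$ is an eigenfunction of the Ornstein-Uhlenbeck operator $\mathcal L$ in $L^2(X_F^2d\mathbb P)$ with eigenvalue $e$. The kernel of $\mathcal L$ consists of the constants, and its other eigenvalues exceed $4\pi^2$.

For the ground state $X\ge0$, so $e=0$. Any other $\Psi$ then has $e\le1$, hence $X=\pm X_F$. This contradicts orthogonality to the ground state, and the gap follows. Now \eqref{rough} shows that $E^{(n)}$ and $\langle\Phi,H^{(n)}\Phi\rangle$ both equal $E_*+O(N^{-1/2})$. Thus $\|\Psi^{(n)}-\Phi\|_2^2\le CN^{-1/2}$.
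\end{proof}

When three particles collide, $\Phi$ is not a good approximation. We describe this region by
\[
S_N=F_3\big(w_3-(1-\sQ)w_3^\beta\big),\qquad\psi=-(H^{(3)}+1)^{-1}S_N,\qquad\gamma_3=F_3+\psi,
\]
and we set $\gamma_2=\ph$. Since $V\ge0$, \eqref{heat} gives
\begin{equation}\label{psi}
|S_N|\le C\varpi(d)\varpi(D),\qquad|\psi|\le\cG|S_N|\lesssim\varpi(D)/N .
\end{equation}
From now on $\Psi=\Psi^{(N)}$.

\begin{lemma}\label{core}
For $l=2,3$ and $x\in\Lambda^l$, we have $\|\Psi(x,\cdot)-\gamma_l(x)\Psi^{(N-l)}\|_2\le CN^{-1/26}$.
\end{lemma}

\begin{proof}
Let $\mathsf u(x)=\|\Psi(x,\cdot)\|_2$ and $\mathsf v(x)=\langle\Psi(x,\cdot),\Psi^{(N-l)}\rangle$. By Lemmas \ref{gauss}(ii) and \ref{gap}, both equal $1+O(N^{-1/4})$ in $L^2$. The two eigenvalue equations give
\[
H^{(l)}\mathsf v=(E_N-E^{(N-l)})\mathsf v-(N-l)\sum_{i\le l}\int\Vp(x_i-y)\big\langle\Psi(x,y,\cdot),\Psi^{(N-l)}(y,\cdot)\big\rangle dy .
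\]
By Proposition \ref{apri} and $\int_\Lambda\Vp f_N\le C/N$, the right-hand side is bounded.

Let $\tau=N^{-1/13}$ and $\gamma=e^{-\tau H^{(l)}}1$. The semigroup has norm at most $C\tau^{-9/4}$ from $L^2$ to $L^\infty$. Duhamel's formula gives $|\mathsf v-\gamma|\le C\tau+C\tau^{-9/4}N^{-1/4}\le C\tau$. In the same way $|\gamma_l-\gamma|\le C\tau$, because $|H^{(l)}\gamma_l|\lesssim1/(Nd)$ and $\|\gamma_l-1\|_2\lesssim1/N$. Finally $\mathsf u\le\gamma+C\tau$, by \eqref{sub}. Hence
\[
\|\Psi(x,\cdot)-\mathsf v(x)\Psi^{(N-l)}\|_2^2=\mathsf u^2-\mathsf v^2\le C\tau .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{triplet}}

\emph{Step 1: comparison of expectations.} We take the expectation of $\cE$ in the three probability densities $\Psi\Phi/\langle\Psi,\Phi\rangle$, $\Phi^2$ and $F^2$. Up to $O(N^{-10})$, the results are
\[
E_N,\qquad\langle\Phi,H_N\Phi\rangle,\qquad\langle F,H_NF\rangle-\|F\nabla U\|_2^2 .
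\]
Since $3\theta<1/26$, we can combine Lemma \ref{local} with Lemma \ref{gauss}(ii), Lemmas \ref{gap}, \ref{core} and \eqref{condPhi}. Up to $o(1/N)$, the three expectations of $R_2$ agree. Those of $R_3$ equal $\binom N3$ times
\[
\int\gamma_3\Phi_3K_3,\qquad\int\Phi_3^2K_3,\qquad\int F_3^2K_3 .
\]
We have $F_3|K_3|\lesssim N^{-2}d^{-2}D^{-2}$. By \eqref{psi} and Lemma \ref{etab},
\begin{equation}\label{logint}
\int N^{-2}d^{-2}D^{-2}\big(|\psi|+|\eta'|+|\eta''|\big)\lesssim N^{-4}.
\end{equation}
So the expectations of $R_3$ differ by $\lesssim1/N$. The spectral gap now gives
\[
\|\Psi-\Phi\|_2^2\le2\big(\langle\Phi,H_N\Phi\rangle-E_N\big)\lesssim N^{-1}+N^{-1/2}\|\Psi-\Phi\|_2 .
\]
Thus $\|\Psi-\Phi\|_2\lesssim N^{-1/2}$, and the expectations of $R$ differ by $\lesssim N^{-1-\theta/3}$. We conclude that
\begin{equation}\label{step1}
E_N-\langle F,H_NF\rangle=\binom N3\int(\gamma_3\Phi_3-F_3^2)K_3-\|F\nabla U\|_2^2+o(N^{-1}).
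\end{equation}

\emph{Step 2: the three-body integral.} We have $\|\eta\|_\infty\lesssim N^{-2\theta}$, $\|\eta''\|_\infty\lesssim N^{-2}$ and
\[
F_3|K_3-w_3+w_3^\beta|\lesssim N^{-2-\theta}d^{-2}D^{-2}.
\]
By \eqref{logint} and Lemma \ref{local}, the integral in \eqref{step1} is $\langle\psi+F_3\eta',S_N-F_3\sQ w_3^\beta\rangle+o(N^{-4})$. From \eqref{eta} and Lemma \ref{etab},
\[
\big|(H^{(3)}+1)(F_3\eta')+F_3\sQ w_3^\beta\big|\lesssim N^{-2-\theta}d^{-2}D^{-2}.
\]
Testing this with $\psi$ shows that the two cross terms cancel up to $o(N^{-4})$. In the term $\int F_3^2\eta'\sQ w_3^\beta$ we may replace $\eta'$ by $\eta_0$. We may also replace $F_3$ by $1$, since $|F_3^2-1|\le C/(Nd)$. Hence the integral equals
\[
-\langle S_N,(H^{(3)}+1)^{-1}S_N\rangle+\langle w_3^\beta,\cG\sQ w_3^\beta\rangle+o(N^{-4}).
\]

\emph{Step 3: the gradient term.} We expand $|\nabla U|^2$ as in the proof of Lemma \ref{local}. In each term we fix the particles common to the two triples and apply Lemma \ref{gauss}(ii) to the others. By \eqref{hoeff}, the resulting error is at most $CN^3\int(N^{-1/2}+|m_{12}|)|\nabla\eta|^2=o(1/N)$. So
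\[
\|F\nabla U\|_2^2=\frac{N^3}6\|\nabla\eta\|_2^2+N^4\langle h_2,P_1P_2X\rangle+\frac{N^5}4\langle h_4,P_1X'\rangle+o(N^{-1}).
\]
Here we may replace $\eta'$ by $\eta_0$ in the definition of $\eta$. By Lemma \ref{pair}(iii), $|\hat\beta(p)|\le C/(N|p|)$. Therefore, on $\cP$,
\[
N^2\hat w_3^\beta\to W_\bp,\qquad N^2\hat\eta\to-\frac{W_\bp}{\sum_ip_i^2\alpha_{p_i}},\qquad N^2\big(|\hat w_3^\beta|+\bp^2|\hat\eta|\big)\le C\sum_{i<j}\frac1{|p_i||p_j|}.
\]
With one momentum fixed at $p$, the sum of $N^4\bp^2|\hat\eta|^2$ is $O(|p|^{-3})$, which is square summable. So $N^4P_1P_2X$ and $N^4P_1X'$ converge in $L^2$. We insert the weak limits of $Nh_2$ and $N^2h_4$. The weight of $p_1^2|\hat\eta|^2$ then becomes $\frac12N^3(1+\sigma_2)(1+\sigma_3)$. The difference $\|\nabla\eta\|_2^2-\langle w_3^\beta,\cG\sQ w_3^\beta\rangle$ has summands $O(|\bp|^{-4}|\hat w_3^\beta|^2)$, so dominated convergence applies to it as well. Altogether,
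\begin{equation}\label{step3}
\begin{split}
6N\big(\langle F,H_NF\rangle-E_N\big)={}&N^4\langle S_N,(H^{(3)}+1)^{-1}S_N\rangle\\
&+\sum_\cP W_\bp^2\Big[\frac1{\alpha_{p_1}\alpha_{p_2}\alpha_{p_3}\sum_ip_i^2\alpha_{p_i}}-\frac1{1+\bp^2}\Big]+o(1),
\end{split}
\end{equation}
where the sum converges absolutely.

\emph{Step 4: from the torus to $\bR^6$.} The first term in \eqref{step3} is $\int_0^\infty e^{-\tau}I(\tau)d\tau$, with $I(\tau)=N^4\langle S_N,e^{-\tau H^{(3)}}S_N\rangle$. The functions $N^2S_N$ converge in $L^1$, and the limit has Fourier coefficients $W_\bp\one_\cP$. By \eqref{defect} and the semigroup property,
\[
\int_t^\infty e^{-\tau}I(\tau)\,d\tau\to\sum_\cP e^{-t(1+\bp^2)}\frac{W_\bp^2}{1+\bp^2}.
\]
Adding the sum in \eqref{step3} gives $-6\Gamma_t^{(3)}$, up to an error that vanishes as $t\to0$.

For $\tau\le t$, \eqref{heat} gives $I(\tau)\le C\min(N^2,1/\tau)$, so dropping $e^{-\tau}$ costs $O(t)$. Let $I'(\tau)$ be the analogue of $I(\tau)$ on $\bR^6$, with potential $V_N$ and source $S'=N^2S(N\cdot)$. By scaling, $\int_0^tI'=-6\fd^{(3)}_{N^2t}$. Put $S''=\one_{D\le1/8}S'$. Lemma \ref{pair} gives
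\[
|S_N-S''|\le CN^{-2}d^{-2}+CN^{-1}\varpi(d)\varpi(D).
\]
By \eqref{heat}, replacing both sources by $S''$ changes the integrals over $[0,t]$ by $O(\sqrt t)+o(1)$.

Now fix $L>1$. For $L/N^2\le\tau\le t$, \eqref{defect} lets us replace both semigroups by the free ones, at a total cost $O(L^{-1/8})$. On the support of $S''$, the two free kernels differ by $O(e^{-c/\tau})$.

For $\tau\le L/N^2$ we use the Feynman-Kac formula. A path starting in $\{D\le1/8\}$ leaves $\{D\le1/4\}$ with probability $o(1)$. Until then it sees the same potential in both problems, except for the periodization of $V_N\one_{|x|>1/2}$. By \eqref{shell}, the expected time integral of the latter is $O(1/N)$. By Cauchy-Schwarz, the two integrands differ by $o(N^4\|S''\|_2^2)=o(N^2)$.

Letting $N\to\infty$, then $L\to\infty$ and then $t\to0$ completes the proof.\qed

\appendix

\section{The pair function: proof of Lemma \ref{pair}}\label{appA}

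For a radial function $k$, the mean of $k(x-\cdot)$ over the sphere of radius $\rho$ is
\begin{equation}\label{shell}
\frac1{2\rho|x|}\int_{||x|-\rho|}^{|x|+\rho}\tau k(\tau)\,d\tau .
\end{equation}
Suppose that $k$ is supported in $|x|\le1/8$ and that $\rho\ge1/4$. Then the prefactor is $O(\rho^{-2})$ on the support, and only $O(\rho^2)$ lattice translates of $k$ contribute to the mean of its periodization. Up to a smooth function, $G$ is the periodization of such a $k$, with $\tau k(\tau)$ bounded. So its means over these spheres are uniformly bounded and Lipschitz. The same holds for $1/|x|$, by Newton's theorem. For $\rho\le1/4$ we use that $\Gr$ is smooth on $(-1,1)^3$. This proves the first statement.

Next, $\hat s(p)=g_p^2/(4|p|^4)+O(|p|^{-6})$ and $G*G$ is Lipschitz. So $s$ and $N(1-f_N-u)=s-\frac N2\Gr*\mu_N$ are bounded in $W^{1,\infty}$. Define
\[
\ph=c\exp\Big(\frac sN-\frac12G*\vartheta\Big),\qquad\vartheta=V_N-2\cdot\one_{|x|\le1/4}|\nabla\log f_N|^2,
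\]
with the convolution taken over $\bR^3$.

Let $\Omega=\log f_N+1-f_N$. On $|x|\le1/4$ we have $\vartheta-\mu_N=2\Delta\Omega$. Outside this ball, $\vartheta-\mu_N=V_N(1-f_N)$ has mass $O(N^{-2})$, and $\Omega,\nabla\Omega=O(N^{-2})$. For the inner part we use Newton's theorem and $\Delta\Gr=1$ on $(-1,1)^3$. For the outer part we use the bound on spherical means. This gives
\[
\log\ph=c'+\log f_N+(1-f_N-u)+O(N^{-2})\quad\text{in }W^{1,\infty}([-1/2,1/2]^3).
\]
In particular $e^{-c'}\ph=1-u+O(N^{-2}|x|^{-1})$. Normalization gives $c'=O(N^{-2})$, which proves (i).

Differentiating the definition of $\ph$,
\[
w=\int\vartheta-\frac{2\Delta s}N+2\cdot\one_{|x|\le1/4}|\nabla\log f_N|^2-2\Big|\nabla\log f_N+\frac{\nabla\ell}N\Big|^2 .
\]
Since $\int\vartheta=g/N+O(N^{-2})$ and $-\Delta s=N^2\nabla u\star\nabla u$, this proves (ii).

Finally, $b^s$ is radial, hence a gradient. The measure $2\operatorname{div}\beta$ is the sum of $2\Delta s/N-\int\vartheta$, the periodization of $\vartheta\one_{|x|>r}$, and a surface measure on $|x|=r$. Each has total variation $O(1/N)$, which proves (iii).\qed

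\section{A-priori bounds: proof of Proposition \ref{apri}}\label{appB}

Clearly $E^{(n)}\ge E^{(n-1)}$. The bosonic ground state is also the ground state without symmetry restriction. Following \cite{Dy}, we use the trial function $\Psi^{(n-1)}f_N(\min_{j<n}|x_{nj}|)$. Its norm is bounded below. Its energy exceeds $E^{(n-1)}$ by at most $Cn\int_\Lambda(2|\nabla f_N|^2+\Vp f_N^2)\le C$.

\emph{Proof of (i).} Let $\mathsf u(x)=\|\Psi(x,\cdot)\|_2$. In the Feynman-Kac formula, drop the interaction between the first $l$ particles and the others. This gives a Schr\"odinger inequality in the sense of \cite{HO}:
\begin{equation}\label{sub}
\mathsf u\le e^{Cl\tau}e^{-\tau H^{(l)}}\mathsf u\qquad(\tau>0).
\end{equation}
With $\tau=1$ we get $\mathsf u\le C^l$. Letting $\tau\to0$ gives $(-\Delta+V_N(x_{12})-Cl)\mathsf u\le0$. On $|x_{12}|<\delta$, the function $\mathsf w=f_N(x_{12})(2-x_{12}^2/\delta^2)$ satisfies $(-\Delta+V_N(x_{12}))\mathsf w\ge6\delta^{-2}\mathsf w$. For $l\le4$ and small fixed $\delta$, the maximum principle gives $\mathsf u\le C\mathsf w$ there.

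\emph{Proof of (ii).} Call the quantity to be bounded $\cA$, and note that $n\|Q_1\Psi\|_2^2\le\cA$. Inserting $P_j+Q_j$ on both sides of $e^{ip\cdot x_j}$ gives the standard bound
\begin{equation}\label{rhop}
\Big\|\sum_je^{ip\cdot x_j}\Psi\Big\|_2^2\le CN(1+\cA)\qquad(p\ne0).
\end{equation}
By (i), a given ball of radius $N^{-1/4}$ contains at least $l$ particles with probability at most $(CN^{1/4})^l/l!$. Hence, outside an event of probability $O(e^{-N^{1/5}})$,
\begin{equation}\label{good}
\sum_je^{\tau\Delta}\delta_{x_j}\le CN(1+N^{-3/4}\tau^{-3/2})\qquad(\tau>0).
\end{equation}
We use \eqref{good} only in quadratic forms of polynomially bounded norm, so the exceptional event is negligible.

Fix a small $\eps>0$. Below, $C$ does not depend on $\eps$, and $N$ is large depending on $\eps$. Freeze $x_2,\dots,x_n$ and set
\[
\phi=\Psi(\cdot,x_2,\dots,x_n),\qquad q_j=(L\phi)(x_j),\qquad\Omega=\sum_{j\ge2}q_j\,\omega_\eps(\cdot-x_j),\qquad\omega_\eps=(1-e^{\eps\Delta})\omega .
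\]
Here $L$ is the multiplier $e^{-\eps p^2}g_p/g$, a convolution with a probability density. We complete the square in the kinetic energy and use $V_N\phi^2\ge V_N(2q_jf_N\phi-q_j^2f_N^2)$ around each $x_j$. Since $-2\Delta\omega_\eps=(1-e^{\eps\Delta})\mu_N^{\rm per}$ and $2\|\nabla\omega_\eps\|_2^2+\int f_Nd\mu_N\le g/N+CN^{-2}$, we get
\begin{equation}\label{square}
\|\nabla\phi\|_2^2+\frac12\sum_j\int\Vp(\cdot-x_j)\phi^2\ge\|\nabla(\phi+\Omega)\|_2^2+\Big(\frac g{2N}-\frac C{N^2}\Big)\sum_jq_j^2-\sum_{j\ne k}q_jq_kK_{jk},
\end{equation}
where
\[
K=\nabla\omega_\eps\star\nabla\omega_\eps=\frac14\int_0^\eps\big(e^{\tau\Delta}-e^{(\tau+\eps)\Delta}\big)\mu_N^{\rm per}*\mu_N^{\rm per}\,d\tau .
\]
Let $\mathbb E=n\int dx_2\cdots dx_n$. Applied to the left-hand side of \eqref{square}, it gives the eigenvalue, which is at most $gN/2+C$.

For the second term on the right, let $\tilde a_y=a(L\delta_y)$ be the smeared annihilation operator. The commutation relations and Cauchy-Schwarz give
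\[
\mathbb E\sum_jq_j^2=\int\|\tilde a_ya_y\Psi\|^2dy\ge\int\|\tilde a_y^*a_y\Psi\|^2dy-C_\eps N\ge\langle\Psi,d\Gamma(L)\Psi\rangle^2-C_\eps N .
\]
Since $1-L\le C\eps^{1/4}|p|^{1/2}$, this term contributes at least $gN/2-C_\eps-C\eps^{1/4}\cA$.

In the last term of \eqref{square}, the part $\tau<1/N$ of $K$ has $L^1$ norm $O(N^{-3})$. By (i) and $|q_j|\le C_\eps\|\phi\|_2$, it contributes at most $C_\eps$. The remaining part $K'$ has mean zero, $\|K'\|_2\le C\eps^{1/4}N^{-2}$ and, by \eqref{good},
\[
\sup_x\sum_k|K'(x-x_k)|\le C\eps/N .
\]
Write $q_j=\bar\phi+q_j'$ with $\bar\phi=\int\phi$. Jensen's inequality and \eqref{good} give $\sum_jq_j'^2\le CN\|\phi-\bar\phi\|_2^2$. By Schur's test, the terms $q_j'q_k'$ contribute at most $C\eps\cA$.

Let $Z=\sum_{k\ge3}K'_{2k}$. By \eqref{rhop} and the last display,
\[
\|ZP_2P_1\Psi\|_2+\|ZQ_2P_1\Psi\|_2\le C\eps^{1/4}N^{-3/2}(1+\cA)^{1/2}.
\]
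By Cauchy-Schwarz, the terms $\bar\phi q_j'$ contribute at most $C\cA^{1/2}N^{3/2}\|ZP_1\Psi\|_2$. The terms $\bar\phi^2$ contribute $n(n-1)\langle P_1\Psi,ZP_1\Psi\rangle$, and $P_2ZP_2=0$. Both contributions are therefore bounded by $C\eps^{1/4}(1+\cA)$. Altogether,
\[
\mathbb E\|\nabla(\phi+\Omega)\|_2^2\le C_\eps+C\eps^{1/4}\cA .
\]

Finally, \eqref{rhop} and the bound on $\sum_jq_j'^2$ give $\mathbb E|\sum_jq_je^{ip\cdot x_j}|^2\le CN^2(1+\cA)$. Also $\sum_p|p|^{1/2}\hat\omega_\eps(p)^2\le C\eps^{1/4}N^{-2}$. Hence
\[
\cA\le2\,\mathbb E\|\nabla(\phi+\Omega)\|_2^2+2\,\mathbb E\|(-\Delta)^{1/8}\Omega\|_2^2\le C_\eps+C\eps^{1/4}\cA .
\]
Choosing $\eps$ small proves (ii).\qed

\end{document}
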